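\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tvp}{\tilde\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{On the global existence for the Muskat problem\\
without the Rayleigh--Taylor condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A drop that travels through another fluid in a porous medium violates the
Rayleigh--Taylor condition at all times. Without surface tension its motion is
ill-posed in Sobolev spaces. We prove three results on this problem, for every
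ratio of viscosities, in the plane and in a channel. First, we obtain an exact
transport identity for the complexified interface. Second, we prove global
existence of classical solutions and nonlinear asymptotic stability for the
circular drop, and for a Taylor--Saffman drop of any prescribed area in a
channel. The hypothesis is that the Cauchy transform of the initial drop
continues analytically, with small integrable derivative, to a half-strip ahead
of it. Third, we prove a converse: a classical solution can approach these drops
at an integrable rate only if such a continuation exists in a narrower
half-strip. Previous global stability results for drops of one viscous fluid in
another relied on surface tension \cite{YT1,YT2,GGPS2,GGPS3,GGHPS}.
\end{abstract}

{\bf Mathematics subject classification:} 35R35, 35A01, 35B40, 76S05, 76D27

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

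The Muskat problem describes two immiscible incompressible fluids in a porous
medium, or in a Hele-Shaw cell. With permeability and gravity set equal to one,
each fluid obeys Darcy's law
$$
\mu u=-\nabla p-(0,\rho),\qquad \nabla\cdot u=0,
$$
where $\mu$ is its viscosity and $\rho$ its density. In the absence of surface
tension, the pressure $p$ and the normal velocity are continuous across the
interface.

The global theory has been built on the Rayleigh--Taylor condition, which makes
the problem parabolic. Small perturbations of the stable flat state were treated
in \cite{SCH,CG}. Constantin, C\'ordoba, Gancedo and Strain \cite{CCGS} obtained
global solutions for graphs of slope less than one, and for data of explicit
size in a Wiener norm. Their results were extended in \cite{Cam,CL,AN}, and to
unequal viscosities in \cite{GGPS1}. Large graphs can turn over \cite{CCFGL} and
then lose smoothness \cite{CCFG}. Where the Rayleigh--Taylor condition fails,
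the problem is ill-posed in Sobolev spaces \cite{SCH,CG}. Analytic data still
have local solutions \cite{CCFGL}, and less regular data have local mixing
solutions \cite{CFM}.

A closed interface never satisfies the Rayleigh--Taylor condition. The global
results for drops in \cite{YT1,YT2,GGPS2,GGPS3}, and the recent
three-dimensional result \cite{GGHPS}, all use surface tension to control the
unstable front. If the drop has \emph{zero viscosity}, the problem without
surface tension is linearized by the Cauchy transform \cite{Ri,EE}. In that case
there are explicit solutions which converge to a disc \cite{KMV}, or to a
Taylor--Saffman bubble \cite{VM}. With two viscous fluids this linearization is
lost, and only special exact solutions are available \cite{Ho,Cr}. We show that
the convergence nevertheless persists for every viscosity ratio.

Let a fluid with parameters $\mu^1>0$, $\rho^1$ fill a Jordan domain
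$\Omega(t)$ with boundary $\Gamma(t)$. It is surrounded by a fluid with
parameters $\mu^2>0$, $\rho^2$ and velocity $(0,U)$ at infinity. We assume that
the driving force
$$
G=\rho^2-\rho^1+(\mu^2-\mu^1)U
$$
is not zero. We pass to the frame of the fluid at infinity, and identify the
plane with $\C$ so that $(0,G)$ points along the positive real axis. The unit of
time is chosen so that $|G|=\mu^1+\mu^2$. Put
$$
A=\frac{\mu^1-\mu^2}{\mu^1+\mu^2},\qquad a=1-A,\qquad b=1+A.
$$
A parameter $\beta\in[0,1)$ fixes the geometry. For $\beta=0$ the flow fills the
plane. For $\beta>0$ it has period $2\pi i/\beta$, and solutions symmetric about
the real axis are flows in a channel with impermeable walls.

The complex conjugates $W_1,W_2$ of the velocities are holomorphic inside and
outside the drop, and $W_2$ tends to zero at infinity. Orient $\Gamma(t)$
counterclockwise and let $V$ be its outward normal velocity. The interface
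conditions become
\begin{equation}\label{muskat}
V\,ds=\im(W_1\,dz)=\im(W_2\,dz),\qquad
\re\big((bW_1-aW_2-2)\,dz\big)=0 .
\end{equation}
For a given $C^{2,\alpha}$ curve, $0<\alpha<1$, the last two equalities are a
transmission problem for the pressure. They determine $W_1,W_2$, which are
$C^{1,\alpha}$ up to the curve \cite[Ch.~3, \S16]{LU}. A \emph{classical
solution} is a family of embedded curves satisfying \eqref{muskat}, with a
regular parametrization in $C_tC^{2,\alpha}\cap C^1_tC^1$. The Rayleigh--Taylor
condition reads $AV-n_1>0$, where $n$ is the outer normal. It cannot hold on all
of $\Gamma(t)$, because $AV-n_1$ has mean zero.

Define
$$
\chi(z)=\frac{e^{\beta z}-1}{\beta},\qquad
P(\xi)=\frac{\log(1+\beta\xi)}{\beta},\qquad
K(z)=\frac{\beta}{1-e^{-\beta z}},
$$
with $\chi(z)=P(z)=z$ and $K(z)=1/z$ if $\beta=0$. For $\beta r<1$ the set
$D_r=P(\{|\xi|<r\})$ is convex. The drop $D=D_1$ travels with velocity $1$, and
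on it $AV-n_1=-an_1$. For $\beta=0$ it is the unit disc. For $\beta>0$ it is one
of the drops of Taylor and Saffman \cite{TS}: the one that, in the limit
$\mu^1\to0$ without gravity, moves twice as fast as the surrounding fluid. After
scaling, every ratio of drop area to squared channel width is obtained. As
$\beta\to1$ the front of $D$ tends to the finger that fills half of the channel.

The unknown we use is the \emph{Cauchy transform} of the drop,
\begin{equation}\label{phi}
\vp(z)=\frac1{2\pi i}\oint_\Gamma \bar\zeta\,K(\zeta-z)\,d\zeta,
\qquad z\in\Omega .
\end{equation}
It vanishes for $\Omega=D$. When the viscosities are equal, $W_1=1+\vp'$. Our
three results are as follows.

\medskip

1) In Section \ref{sec:id} we show that the complexified interface is
transported by the holomorphic system
\begin{equation}\label{char}
\dot z=b\,W_1^*(\zeta)-1,\qquad \dot\zeta=a\,W_2(z)+1,
\end{equation}
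where $f^*(\zeta)=\overline{f(\bar\zeta)}$. Thus a point outside the drop is
driven by the flow at its mirror point inside, and conversely. In the frame
moving with velocity $1$, the Cauchy transform satisfies
$$
\vp_t=a\,\vp'+N(\vp),
$$
with $N$ quadratically small near $D$. The linear part is a translation, which
carries information from ahead of the drop towards it.

\medskip

2) In Section \ref{sec:global} we prove global existence. Suppose that $\vp_0$
is small and holomorphic in a half-strip that contains $\overline D$ and extends
forward, and that $\vp_0'$ has small integral along it. Then the solution is
analytic for all time, and
$$
\Omega(t)-t\longrightarrow D+\overline{\vp_0(+\infty)}
\qquad\mbox{as } t\to\infty,
$$
with an error in the shape that is integrable in time. The Rayleigh--Taylor
condition fails on the front of these drops at every time. As far as we know,
this is the first nonlinear asymptotic stability theorem for a drop of one
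viscous fluid in another without surface tension.

\medskip

3) In Section \ref{sec:conv} we prove a converse for classical solutions, with
no analyticity assumed. Suppose that the $C^{2,\alpha}$ distance to the
translates of $D$ is small, both uniformly and in $L^1(0,T)$. Then $\vp_0$
continues analytically to a distance $a(T-1)$ ahead of the drop, and the
integral of $|\vp_0'|$ there is controlled by that distance to $D$.

\medskip

The use of Schwarz functions in two-phase flow follows \cite{Ho,Cr}.
Continuation along complex characteristics goes back to Lewy \cite{Le}, and the
motion of complex singularities of such interfaces was studied in
\cite{Ta,SCH,CCFG}. Stabilization of a moving disc by convection was analyzed in
\cite{EMS}, for a linearized one-phase model. Our fixed point argument uses a
weighted norm of the type introduced in \cite{Caf}.

The results are perturbative and two-dimensional, and the constants are not
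explicit. Uniqueness is proved only among analytic solutions near $D$. The
half-strip in 2) is slightly wider than the drop, while the one in 3) is
slightly narrower. Nothing here decides whether a stable graph with large
bounded slope can become singular.

\section{A transport identity}\label{sec:id}

We begin with the identity behind \eqref{char}. It needs no smallness.

\begin{prop}\label{prop:char}
Let $z(\theta,t)$ be any regular $C^1$ parametrization of a classical solution.
Then on the interface
\begin{equation}\label{ident}
\bar z_t-(aW_2+1)=\frac{\bar z_\theta}{z_\theta}\,
\big(z_t-(b\overline{W_1}-1)\big).
\end{equation}
\end{prop}

\begin{proof}
Put $m=\bar z_\theta/z_\theta$ and $Y=\bar z_t-mz_t$. Since
$V\,ds=\im(\bar z_tz_\theta)\,d\theta$, the conditions \eqref{muskat} read
$$
Y=W_1-m\overline{W_1}=W_2-m\overline{W_2},\qquad
b(W_1+m\overline{W_1})-a(W_2+m\overline{W_2})=2(1+m).
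$$
Substitute $W_1=Y+m\overline{W_1}$ and $m\overline{W_2}=W_2-Y$ in the last
equation. As $a+b=2$, this gives $Y=aW_2+1-m(b\overline{W_1}-1)$, which is
\eqref{ident}.
\end{proof}

In other words, the velocity of the curve $(z,\bar z)\subset\C^2$ differs from
the field \eqref{char} by a \emph{complex} multiple of its tangent vector.

Next we derive the equation for $\vp$. For a one-form $\nu$ on $\Gamma$ write
$$
\Ca[\nu](z)=\frac1{2\pi i}\oint_\Gamma K(\zeta-z)\,\nu(\zeta),
\qquad Tf=\Ca[\bar f\,d\bar\zeta]\quad\mbox{in }\Omega .
$$
We have
\begin{equation}\label{kernel}
K(\zeta-z)=\frac{\chi'(\zeta)}{\chi(\zeta)-\chi(z)}
=\frac{\chi'(z)}{\chi(\zeta)-\chi(z)}+\beta .
\end{equation}
Hence $\Ca[f\,d\zeta]$ is the usual Cauchy integral of $f$ in the variable
$\chi$. The point $\chi=\infty$ corresponds to $\re z=+\infty$. Integration by
parts gives $T1=\vp'$. Let $E=-\Ca[\bar\zeta\,d\zeta]$ outside the drop. By the
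Plemelj formula,
\begin{equation}\label{plemelj}
\bar z=\vp(z)+E(z)\quad\mbox{on }\Gamma .
\end{equation}

\begin{prop}\label{prop:equiv}
{\rm(a)} Let $\Gamma$ be a $C^{2,\alpha}$ curve, and let
$W_1\in C^{1,\alpha}(\overline\Omega)$ be holomorphic in $\Omega$. Then $W_1$ is
the interior velocity determined by $\Gamma$ if and only if
$$
W_1+A\,TW_1=1+\vp' .
$$
{\rm(b)} A family of curves in $C_tC^{2,\alpha}\cap C^1_tC^1$ enclosing a
constant area is a classical solution if and only if $\vp_t=W_1-TW_1$.
\end{prop}

\begin{proof}
We first observe that a continuous real form $\nu$ with $\oint\nu=0$ and
$\Ca[\nu]=0$ in $\Omega$ vanishes. Indeed, by \eqref{kernel} the potential
$\oint\log|\chi(\zeta)-\chi(z)|\,\nu(\zeta)$ is constant in $\Omega$. As a
function of $\chi$ it is continuous, and it is bounded and harmonic outside the
curve. So it is constant everywhere, and $\nu=0$.

(a) Let $W_2$ solve the exterior Neumann problem
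$\im(W_2\,d\zeta)=\im(W_1\,d\zeta)$ with a bounded single-valued potential. Then
$\Ca[W_2\,d\zeta]=0$ in $\Omega$, and therefore
$\Ca[\overline{W_2}\,d\bar\zeta]=TW_1-W_1$. The real form
$\nu=2\re((bW_1-aW_2-2)\,d\zeta)$ has integral zero, and
$$
\Ca[\nu]=b(W_1+TW_1)-a(TW_1-W_1)-2(1+\vp')=2(W_1+A\,TW_1-1-\vp').
$$
The observation gives (a).

(b) The Cauchy--Pompeiu formula gives
$\vp=\bar z+\pi^{-1}\int_\Omega K(\zeta-z)\,dA(\zeta)$, so
$\vp_t=2i\,\Ca[V\,ds]$. Also $W_1-TW_1=2i\,\Ca[\im(W_1\,d\zeta)]$. Apply the
observation to $V\,ds-\im(W_1\,d\zeta)$.
\end{proof}

Write $W_1=1+w$ and replace $\Omega(t)$ by $\Omega(t)-t$. This changes
$\vp(z,t)$ into $\vp(z+t,t)-t$. By Proposition \ref{prop:equiv}, the Muskat
problem in the moving frame is
\begin{equation}\label{main}
\vp_t=a\,\vp'-b\,Tw,\qquad w+A\,Tw=a\,\vp',\qquad
|\Omega(t)|=\mbox{const}.
\end{equation}

On $\partial D$ we have
$$
\bar z=S_0(z):=P(1/\chi(z)),
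$$
and $S_0$ is holomorphic for $|\chi|>\beta$ and vanishes at $\chi=\infty$. So
for the drop $D$ we have $\vp=0$, $E=S_0$, $W_1=1$ and $W_2=-S_0'$. Moreover
$\bar w\,d\bar\zeta=w^*(S_0)S_0'\,d\zeta$, and $w^*(S_0)S_0'$ is holomorphic
outside $D$ and vanishes at $\chi=\infty$. Consequently
\begin{equation}\label{T0}
T=0\quad\mbox{for the drop }D .
\end{equation}
This cancellation is what distinguishes $D$ in the argument that follows.

\section{A global existence result for drops without surface tension}
\label{sec:global}

Fix $R>1$ with $\beta R<1$, and put $\sigma=R^{1/5}$. In this section the
constants depend only on $A$, $\beta$ and $R$. Lemma \ref{lem:inv} below assigns
to each small $\vp\in H^\infty(D_{\sigma^3})$ the unique drop $\Omega[\vp]$ near
$D$ that has area $|D|$ and Cauchy transform $\vp$. We use this to describe the
initial data.

Let $1\le L\le\infty$, and let $\vp_0$ be holomorphic in
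$\bigcup_{0\le s\le L}(s+D_R)$. Define
$$
H(s)=\sup_{s+D_R}|\vp_0'|\quad(0\le s\le L),\qquad
\ep=|\vp_0(0)|+\int_0^LH(s)\,ds .
$$
Extend $H$ by zero, and put
$$
k(s)=(1+|s|)^{-3},\qquad M=\frac{k*H}{\int H},
$$
with $M=k$ if $\vp_0$ is constant. The function $M$ is positive and continuous
and tends to zero at infinity. Since $\int k=1$ and $k*k\le Ck$,
\begin{equation}\label{M}
M\le1,\qquad \int_\R M=1,\qquad k*M\le CM .
\end{equation}

\begin{thm}\label{thm:global}
There is $\ep_0>0$, independent of $L$, such that for $\ep\le\ep_0$ the problem
\eqref{muskat} has a classical solution on $0\le t\le L/a$ with
$\Omega(0)=\Omega[\vp_0]$. The interface is real analytic and has the form
$$
\Gamma(t)=\big\{t+c(t)+P(e^{i\theta})+f(\theta,t)\big\},
$$
where, for every $j\ge0$,
\begin{equation}\label{decay}
|c(t)|\le C\ep,\qquad \|f(\cdot,t)\|_{C^j}\le C_j\,\ep\,M(at).
\end{equation}
If $L=\infty$, the solution is global and $c(t)\to\overline{\vp_0(+\infty)}$ as
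$t\to\infty$. The solution is unique in the analytic class specified in Section
\ref{sec:end}.
\end{thm}

\begin{rem}
If $L=\infty$ and $H(s)=O(s^{-p})$ with $1<p\le3$, the shape converges at the
rate $t^{-p}$. For example, let $\vp_0=\lambda/(z-z_0)$, with $z_0$ outside the
closed half-strip and $\lambda$ small. Then the solution is global and the rate
is $O(t^{-2})$.
\end{rem}

The proof occupies the rest of this section. We first recover the drop from
$\vp$, and then continue the nonlinear term of \eqref{main} to the half-strip.
That term loses one derivative, with a coefficient of size $\ep M(at)$. Since
this coefficient is integrable in time, a finite decrease in the width of the
half-strip absorbs the loss for all time.

\subsection{Recovering the drop from its Cauchy transform}

Let $\W$ be the Banach algebra of series $\sum f_n\xi^n$ on $|\xi|=1$, with norm
$\sum|f_n|\sigma^{|n|}$. Let $\Pi$ be the projection onto the powers $n\ge0$. We
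consider curves $P\circ Z$, where
$$
Z(\xi)=\gamma\xi+h(\xi),\qquad \gamma>0,\qquad
h=\sum_{n\ge0}h_n\xi^{-n}.
$$
If $\|Z-\xi\|_\W$ is small, this is an analytic Jordan curve, and $Z$ is the
exterior conformal map of its image under $\chi$. We write $\|\vp\|$ for the
norm in $H^\infty(D_{\sigma^3})$.

\begin{lemma}\label{lem:inv}
For small $\|\vp\|$ there is a unique $Z=Z[\vp]$ of this form, near $\xi$ in
$\W$, such that $P\circ Z$ bounds a drop $\Omega[\vp]$ with area $|D|$ and
Cauchy transform $\vp$. The map $\vp\mapsto Z[\vp]$ is $C^1$ and Lipschitz. For
small constants $c$ we have $\Omega[\bar c]=D+c$.
\end{lemma}

\begin{proof}
By \eqref{plemelj}, the transform equals $\vp$ exactly when $\bar z-\vp(z)$
extends holomorphically to the exterior and vanishes at $\chi=\infty$. So we
have to solve
$$
\Pi\big(\overline{P\circ Z}-\vp\circ P\circ Z\big)=0,\qquad
\mbox{area}=|D| .
$$
The $n$-th Taylor coefficient of $\vp\circ P$ is at most $\|\vp\|\sigma^{-3n}$,
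and $\|Z\|_\W<\sigma^2$. Hence both equations are $C^1$ in $(\gamma,h,\vp)$ as
maps of real Banach spaces.

At $(1,0,0)$, the derivative of the first equation with respect to $\gamma$ is
zero. Its derivative with respect to $h$ is
$$
h\longmapsto\Pi\big((1+\beta/\xi)^{-1}\bar h\big).
$$
This is an isomorphism onto $\Pi\W$, because it is inverted by
$\bar h=\Pi((1+\beta/\xi)\,\cdot\,)$. The derivative of the area with respect to
$\gamma$ is positive. The implicit function theorem now applies.

Finally, $D+c$ has transform $\bar c$, and it corresponds to
$Z=|e^{\beta c}|\xi+\chi(c)$.
\end{proof}

\subsection{Continuation of the nonlinear term}

Let $\Sigma_\infty=\bigcup_{s\ge0}(s+D_R)$ and $C_r=\partial D_r$. Fix
$r<r'\le R$. If $\zeta\in\overline{D_r}$ and
$z\in\Sigma_\infty\setminus D_{r'}$, then
\begin{equation}\label{Kbound}
|K^{(j)}(\zeta-z)|\le C_j(1+|z|)^{-1-j}.
\end{equation}
Let $E$ and $\tilde E$ be the exterior transforms of $\Omega[\vp]$ and
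$\Omega[\tvp]$. By Lemma \ref{lem:inv} and \eqref{Kbound}, for
$z\in\Sigma_\infty\setminus D_\sigma$ and $j\le3$,
\begin{equation}\label{Ebound}
|E^{(j)}|\le C(1+|z|)^{-1-j},\qquad
|E^{(j)}-\tilde E^{(j)}|\le C\|\vp-\tvp\|(1+|z|)^{-1-j}.
\end{equation}

Suppose that $\vp$ is holomorphic and uniformly small in a convex open set
$\Sigma$, with $D_{\sigma^3}\subset\Sigma\subset\Sigma_\infty$. Put $S=\vp+E$.
Since $S_0$ maps $\Sigma\setminus D_\sigma$ into $\overline{D_{1/\sigma}}$,
\begin{equation}\label{inside}
S(\Sigma\setminus D_\sigma)\subset D .
\end{equation}
Between the interface and $C_{\sigma^2}$ we have $S\in D_\sigma$, by the maximum
principle for $\chi\circ S$.

For $w\in X:=H^\infty(D_\sigma)$, let $g=w^*(S)S'$. On the interface
$g\,d\zeta=\bar w\,d\bar\zeta$, by \eqref{plemelj}. Moving the contour, we see
that the operator $T=T_\vp$ of the drop $\Omega[\vp]$ is given by
\begin{align}
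T_\vp w(z)&=\frac1{2\pi i}\oint_{C_{\sigma^2}}g(\zeta)K(\zeta-z)\,d\zeta,
&& z\in D_{\sigma^2},\label{Tnear}\\
T_\vp w(z)&=g(z)+\frac1{2\pi i}\oint_{C_\sigma}g(\zeta)K(\zeta-z)\,d\zeta,
&& z\in\Sigma\setminus\overline{D_\sigma}.\label{Tfar}
\end{align}
The two formulas agree where both apply, so $T_\vp w$ is holomorphic in all of
$\Sigma$.

On $C_\sigma$ and $C_{\sigma^2}$, the bounds \eqref{Ebound}, \eqref{inside} and
Cauchy's estimates give
\begin{equation}\label{gdiff}
|g-\tilde g|\le C\|w\|_X\|\vp-\tvp\|,
\end{equation}
where $\tilde g$ is formed from $\tvp$ and the same $w$. Thus
$\|T_\vp-T_{\tvp}\|_{X\to X}\le C\|\vp-\tvp\|$. Also $T_0=0$ by \eqref{T0}. A
Neumann series therefore solves the second equation in \eqref{main}, and its
solution $w_\vp=(1+AT_\vp)^{-1}a\vp'$ satisfies
\begin{equation}\label{wbound}
\|w_\vp\|_X\le C\|\vp'\|_X,\qquad
\|w_\vp-w_{\tvp}\|_X\le C\big(\|\vp'-\tvp'\|_X+\|\vp-\tvp\|\,\|\tvp'\|_X\big).
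\end{equation}
We set $N(\vp)=-b\,T_\vp w_\vp$. It remains to solve $\vp_t=a\vp'+N(\vp)$.

\subsection{A priori bounds}

Define
$$
\varrho(t)=\sigma^4-\Lambda\int_0^tM(a\tau)\,d\tau,\qquad
\Lambda=\frac{a(\sigma^4-\sigma^3)}2 .
$$
By \eqref{M}, $\varrho(t)\ge R_1:=(\sigma^3+\sigma^4)/2$ for all $t$. At time
$t$ we work in
$$
\Sigma(t)=\bigcup_{0\le s\le L-at}\big(s+D_{\varrho(t)}\big).
$$
For $0\le s\le L-at$ and $z\in s+D_{\varrho(t)}$, put
$\ell=\varrho(t)-|\chi(z-s)|$. Taking the supremum over these pairs $(s,z)$,
define
$$
[\vp]_t=|\vp(0)|+\sup\frac{|\vp'(z)|+\ell^{1/2}|\vp''(z)|}{M(s+at)} .
$$
Integration along the real axis with \eqref{M}, and Cauchy's estimate on a disc
of radius comparable to $\ell$, give
\begin{equation}\label{conseq}
\sup_{\Sigma(t)}|\vp|\le C[\vp]_t,\qquad
|\vp'''(z)|\le C[\vp]_t\,M(s+at)\,\ell^{-3/2}.
\end{equation}

\begin{lemma}\label{lem:nonlin}
Let $[\vp]_t,[\tvp]_t\le\delta$ with $\delta$ small, and put
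$\Delta=[\vp-\tvp]_t$. For $(s,z)$ as above and $j=1,2$,
\begin{align}
\big|(N(\vp)-N(\tvp))^{(j)}(z)\big|
&\le C\delta\Delta\,M(at)\big(M(s+at)\,\ell^{1/2-j}+k(s)\big),\label{Nj}\\
\big|(N(\vp)-N(\tvp))(s)\big|&\le C\delta\Delta\,M(at).\label{N0}
\end{align}
\end{lemma}

\begin{proof}
We first show that for fixed $w\in X$,
\begin{equation}\label{Tj}
\big|(T_\vp w-T_{\tvp}w)^{(j)}(z)\big|
\le C\|w\|_X\,\Delta\,\big(M(s+at)\,\ell^{1/2-j}+k(s)\big).
\end{equation}
If $z\in D_{\sigma^{3/2}}$, then $s$ is bounded, and \eqref{Tj} follows from
\eqref{Tnear} and \eqref{gdiff}.

Otherwise we use \eqref{Tfar}. The function $g$ is the derivative of $F^*(S)$,
where $F'=w$. Hence $\oint_{C_\sigma}g\,d\zeta=0$, and the same holds for
$\tilde g$. By \eqref{Kbound} and \eqref{gdiff}, the integral in \eqref{Tfar}
then contributes at most $C\|w\|_X\Delta(1+|z|)^{-3}$ for $j=1,2$. This is at
most $C\|w\|_X\Delta\,k(s)$.

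For the remaining term we have
\begin{align*}
g'&=w^*(S)S''+(w^*)'(S)(S')^2,\\
g''&=w^*(S)S'''+3(w^*)'(S)S'S''+(w^*)''(S)(S')^3 .
\end{align*}
By \eqref{inside}, each factor $(w^*)^{(i)}(S)$ is bounded by $C\|w\|_X$. It
changes by at most $C\|w\|_X\Delta$ when $\vp$ is replaced by $\tvp$. Now insert
$S=\vp+E$ in the other factors and expand.
\begin{itemize}
\item A product that contains only derivatives of $E$ is $O(k(s))$, by
\eqref{Ebound}.
\item In every other product, the highest derivative of $\vp$ is
$O(\delta M(s+at)\ell^{1/2-j})$, by the definition of $[\vp]_t$ and
\eqref{conseq}. The remaining factors are bounded.
\end{itemize}
The difference of each factor obeys the corresponding bound with $\Delta$ as its
constant. Changing one factor at a time proves \eqref{Tj}.

By \eqref{wbound}, $\|w_{\tvp}\|_X\le C\delta M(at)$ and
$\|w_\vp-w_{\tvp}\|_X\le C\Delta M(at)$. Since $T_0=0$,
$$
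T_\vp w_\vp-T_{\tvp}w_{\tvp}
=(T_\vp-T_0)(w_\vp-w_{\tvp})+(T_\vp-T_{\tvp})w_{\tvp}.
$$
Two applications of \eqref{Tj} give \eqref{Nj}. The same decomposition and
\eqref{Tnear} give \eqref{N0} at $s=0$. For other $s$, integrate \eqref{Nj} with
$j=1$ along the real axis, where $\ell=\varrho(t)\ge1$.
\end{proof}

\subsection{Construction of the solution}

Consider the Banach space of functions $\vp(z,t)$ that are continuous for
$0\le t\le L/a$ and $z\in\Sigma(t)$, are holomorphic in $z$, and satisfy
$[\vp]:=\sup_t[\vp(t)]_t<\infty$. On a small ball of this space define
\begin{equation}\label{duhamel}
\G\vp(z,t)=\vp_0(z+at)+\int_0^tN(\vp(\tau))\big(z+a(t-\tau)\big)\,d\tau .
\end{equation}
This makes sense because $\varrho$ decreases. The integrand is continuous, by
\eqref{Tnear}, \eqref{Tfar} and \eqref{wbound}.

We first bound the linear term. Let $z\in s+D_{\sigma^4}$ with $0\le s\le L$. A
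disc of fixed radius around $z$ lies in $s'+D_R$ whenever $|s'-s|$ is less than
a fixed constant. Averaging Cauchy's estimate over such $s'\in[0,L]$ gives
$$
|\vp_0'(z)|+|\vp_0''(z)|\le C(k*H)(s)\le C\ep M(s).
$$
Also $|\vp_0(at)|\le\ep$. Therefore $[\G0]\le C\ep$.

Now let $[\vp],[\tvp]\le\delta$, and fix $t$, $s$ and $z\in s+D_{\varrho(t)}$.
We apply Lemma \ref{lem:nonlin} at time $\tau$ to the pair
$(s+a(t-\tau),\,z+a(t-\tau))$. The weight $M$ is then evaluated at $s+at$ for
every $\tau$. The quantity $\ell$ equals
$\ell(\tau)=\varrho(\tau)-|\chi(z-s)|$, so $\ell'(\tau)=-\Lambda M(a\tau)$.
Hence
$$
\int_0^t\frac{M(a\tau)}{\ell(\tau)^{1/2}}\,d\tau\le C,\qquad
\int_0^t\frac{M(a\tau)}{\ell(\tau)^{3/2}}\,d\tau\le\frac{C}{\ell(t)^{1/2}} .
$$
By \eqref{M} we also have
$$
\int_0^tM(a\tau)\,k(s+at-a\tau)\,d\tau\le CM(s+at),\qquad
\int_0^tM(a\tau)\,d\tau\le C .
$$
Inserting these bounds in \eqref{Nj} and \eqref{N0}, we obtain
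$$
[\G\vp-\G\tvp]\le C\delta\,[\vp-\tvp].
$$
The constant does not depend on $L$. So for small $\ep$ the map $\G$ has a fixed
point with $[\vp]\le C\ep$.

By \eqref{duhamel}, $\vp$ is $C^1$ in time with values in
$H^\infty(D_{\sigma^3})$, and $\vp_t=a\vp'+N(\vp)$. By Lemma \ref{lem:inv},
$Z[\vp(t)]$ is $C^1$ in time with values in $\W$. The drops $\Omega[\vp(t)]$
have constant area and satisfy \eqref{main}. By Proposition \ref{prop:equiv},
$$
\Omega(t)=t+\Omega[\vp(t)]
$$
is a classical solution with analytic interface.

\subsection{Convergence and uniqueness}\label{sec:end}

Put $c(t)=\overline{\vp(0,t)}$. Then $|c(t)|\le C\ep$ and
$\|\vp(t)-\vp(0,t)\|\le C\ep M(at)$. Since $\Omega[\vp(0,t)]=D+c(t)$, the
Lipschitz bound in Lemma \ref{lem:inv} gives \eqref{decay}, after a rotation of
the parameter.

Let $L=\infty$. By \eqref{duhamel},
$$
\vp(0,t)-\vp_0(at)=\int_0^tN(\vp(\tau))\big(a(t-\tau)\big)\,d\tau .
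$$
The integrand is bounded by $CM(a\tau)$, by \eqref{N0}. For fixed $\tau$ it
tends to zero as $t\to\infty$. This follows from \eqref{Tfar}, because $\vp'$,
$E'$ and the kernel tend to zero along the real axis. Dominated convergence
gives $\vp(0,t)\to\vp_0(+\infty)$.

Uniqueness holds among classical solutions of the form $t+\Omega[\vp(t)]$ with
$\vp(t)$ holomorphic in $D_{R_1}$ and $|\vp|+|\vp'|\le\delta$ there, where
$\delta$ is a small constant. By Proposition \ref{prop:equiv}, such a $\vp$
solves $\vp_t=a\vp'+N(\vp)$ near the origin. By Vitali's theorem and analytic
continuation, the equation integrated in time holds in $D_{R_1}$.

For two such solutions with the same data, let
$u(r,t)=\sup_{D_r}|\vp-\tvp|$. The formulas \eqref{Tnear}--\eqref{wbound} and
Cauchy's estimate give
$$
u(r',t)\le\frac{C}{r-r'}\int_0^tu(r,\tau)\,d\tau,
\qquad \sigma^3\le r'<r\le R_1 .
$$
Iterating $n$ times with equal steps, we get
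$u(\sigma^3,t)\le2\delta(Cnt)^n/n!$. This tends to zero when $t<1/(Ce)$. So the
two solutions agree on a time interval of fixed length, and the argument can be
repeated. Theorem \ref{thm:global} is proved. \qed

\section{Analytic continuation for solutions that stay near the drop}
\label{sec:conv}

We now show that analytic continuation ahead of the drop is forced by the
dynamics. Consider a classical solution on $[0,T]$, with $1<T\le\infty$ and area
$|D|$. Let $c(t)$ now denote the centroid of $\Omega(t)$ minus the centroid of
$D$, and choose the origin so that $c(0)=0$. Suppose that
$$
\Gamma(t)=c(t)+\big\{P\big((1+\eta(\theta,t))e^{i\theta}\big)\big\},
\qquad d(t)=\|\eta(\cdot,t)\|_{C^{2,\alpha}} .
$$

\begin{thm}\label{thm:conv}
Let $0<r<\max_{\overline D}\im z$. There are $\delta,C>0$, depending only on
$A,\beta,\alpha,r$, with the following property. If
\begin{equation}\label{small}
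\sup_{[0,T]}d+\int_0^Td(t)\,dt\le\delta,
\end{equation}
then the Cauchy transform $\vp_0$ of $\Omega(0)$ extends holomorphically to
$$
Q=\{z+s:\ z\in\Omega(0),\ |\im z|<r,\ 0\le s\le a(T-1)\},
$$
and
\begin{equation}\label{L1}
\int_Q|\vp_0'|\,dA\le C\Big(d(0)+\int_0^Td(t)\,dt\Big).
\end{equation}
\end{thm}

\begin{rem}
By \eqref{decay}, the solutions of Theorem \ref{thm:global} satisfy
\eqref{small} when $\ep$ is small. Together, the two theorems determine how long
a drop can stay near $D$. Take $\vp_0=\lambda/(z-z_0)$, with $z_0$ real and
large and $\lambda\ne0$ small. Theorem \ref{thm:global} gives a solution close
to $D$ up to the time $z_0/a-C$. By Theorem \ref{thm:conv}, no classical
solution satisfies \eqref{small} with $T=z_0/a+C$, however small $\lambda$ is.
\end{rem}

The proof follows the system \eqref{char} backward in time, starting from the
front of the drop. The trajectories sweep out a surface in $\C^2$. Proposition
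\ref{prop:char} shows that this surface is a complex curve.

\subsection{Bounds for the velocity}

Write $y=z-c(t)$. In the variable $\chi(y)$, the pressure solves a transmission
problem across the curve $|\chi|=1+\eta$. Straighten this curve by a
diffeomorphism that differs from the identity by $O(d)$ in $C^{2,\alpha}$, and
only near the unit circle. The coefficients and data then differ from those of
$D$ by $O(d)$ in $C^{1,\alpha}$ on each side.

By the Schauder estimate for transmission problems \cite[Ch.~3, \S16]{LU}, the
pressures differ by $O(d)$ in $C^{2,\alpha}$ on each side. Away from the curve,
their difference is bounded and harmonic up to $\chi=\infty$. Therefore, in the
respective fluids and up to the interface,
\begin{equation}\label{vel}
\begin{split}
&|W_1-1|+|W_1'|\le Cd,\\
&|W_2+S_0'(y)|\le Cd\,(1+|\re y|)^{-2},\qquad
|W_2'+S_0''(y)|\le Cd\,k(\re y).
\end{split}
\end{equation}
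The centroid moves with the mean velocity of the drop. Hence
$|\dot c-1|\le Cd$, and then $|\eta_t|\le Cd$.

When $A=0$, the velocities are $1+\vp'$ and $-E'$, as one checks from
\eqref{plemelj}. That case of \eqref{vel} gives, at time zero,
\begin{equation}\label{init}
|\vp_0'|\le Cd(0)\ \mbox{ in }\Omega(0),\qquad
|E'-S_0'|\le Cd(0)(1+|\re z|)^{-2}\ \mbox{ outside}.
\end{equation}

Using the same diffeomorphism, extend $W_1-1$ and $W_2+S_0'$ to a fixed
neighborhood of the interface. The extensions can be taken $C^1$ in space, with
norm $O(d)$, and continuous in time together with their gradients. They need not
be holomorphic.

\subsection{Backward characteristics}

In the variables $y=z-c$ and $v=\zeta-\bar c$, the system \eqref{char} reads
\begin{equation}\label{yv}
\begin{split}
\dot y&=bW_1^*(\bar c+v)-1-\dot c=-a+O(d),\\
\dot v&=aW_2(c+y)+1-\dot{\bar c}=-aS_0'(y)+O(d).
\end{split}
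\end{equation}
At the point $P(e^{i\theta})$ of $\partial D$, the component $n_1$ is a positive
multiple of $\cos\theta+\beta$. So we can choose $\theta_0\in(0,\pi)$ with
$\cos\theta_0>-\beta$ and $\im P(e^{i\theta_0})>r$. On
$[-\theta_0,\theta_0]$, the function $\im P(e^{i\theta})$ has positive
derivative.

For $|\theta|\le\theta_0$ and $0\le\tau\le T$, solve \eqref{yv} backward from
time $\tau$, with
$$
y(\tau)=y_0(\theta,\tau):=P\big((1+\eta(\theta,\tau))e^{i\theta}\big),
\qquad v(\tau)=\overline{y_0(\theta,\tau)} .
$$
By \eqref{yv}, both $\dot y+a$ and $\frac d{dt}(v-S_0(y))$ are $O(d)$. It
follows from \eqref{small} and a continuity argument that the trajectory exists
down to $t=0$. With $u=\tau-t$, it satisfies
\begin{equation}\label{traj}
y(t)=P(e^{i\theta})+au+O(\delta),\qquad v(t)=S_0(y(t))+O(\delta).
\end{equation}

We claim that for $t<\tau$ the point $c+y$ lies outside the drop, and the point
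$c+\bar v$ lies inside. For $y=x+ix_2$ and $\beta>0$ we have
$$
\partial_x|\chi(y)|^2=\frac2\beta\,e^{\beta x}\big(e^{\beta x}-\cos\beta x_2\big),
$$
and for $\beta=0$ this derivative is $2x$. It is positive at
$P(e^{i\theta})$, and it stays positive as $x$ increases. Consider the
unperturbed trajectory $y=P(e^{i\theta})+au$, $v=S_0(y)$. Along it,
$|\chi(y)|$ increases and $|\chi(\bar v)|=1/|\chi(y)|$ decreases. For
$0\le u\le1$ both rates are bounded below by a positive constant.

For $u\le1$, the true trajectory and its velocity differ from the unperturbed
ones by $O(\delta)$. Moreover $\eta$, evaluated at the argument of $\chi(y)$ or
of $\chi(\bar v)$, changes at a rate $O(\delta)$. This proves the claim for
$0<u\le1$. For $u\ge1$, by \eqref{traj}, $|\chi(y)|$ and $|\chi(\bar v)|$ stay
at a fixed distance from $1$, on the correct sides. The claim follows.

Thus the vector field is holomorphic along the trajectory, and the variational
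equation is complex linear:
\begin{equation}\label{var}
\dot p=b\,(W_1^*)'\,q,\qquad \dot q=a\,W_2'\,p .
\end{equation}
By \eqref{vel} and \eqref{traj}, its two coefficients are bounded by $Cd(t)$ and
$Ck(\tau-t)$. Let $(p,q)$ be the solution with value
$(\partial_\theta y_0,\partial_\theta\bar y_0)$ at time $\tau$. Gronwall's
inequality gives
\begin{equation}\label{pq}
|p|+|q|\le C,\qquad p(t)=\partial_\theta P(e^{i\theta})+O(\delta),
\qquad 0\le t\le\tau .
\end{equation}

\subsection{Construction of the continuation}

Let $(Y,\Upsilon)(\theta,\tau)$ be the value of $(y,v)$ at $t=0$. This is a
$C^1$ function of $(\theta,\tau)$, and
$\partial_\theta(Y,\Upsilon)=(p,q)(0)$. Its derivative in $\tau$ is the value at
$t=0$ of the solution of \eqref{var} whose value at time $\tau$ is
$$
\big(\partial_\tau y_0-\dot y(\tau),\ \partial_\tau\bar y_0-\dot v(\tau)\big).
$$
By Proposition \ref{prop:char}, this vector equals
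$\omega\,(\partial_\theta y_0,\partial_\theta\bar y_0)$, where
$$
\omega=\frac{\partial_\tau y_0-\dot y(\tau)}{\partial_\theta y_0}
=\frac{a+O(\delta)}{\partial_\theta y_0}\in\C .
$$
Since \eqref{var} is complex linear, we conclude that
\begin{equation}\label{CR}
\partial_\tau(Y,\Upsilon)=\omega\,\partial_\theta(Y,\Upsilon).
\end{equation}

By \eqref{traj}, \eqref{pq} and \eqref{CR}, the map $Y$ is $O(\delta)$-close in
$C^1$ to $P(e^{i\theta})+a\tau$. The latter map is bi-Lipschitz on the convex
set $[-\theta_0,\theta_0]\times[0,T]$, uniformly in $T$. Hence $Y$ is a
bi-Lipschitz $C^1$ embedding.

The image of $Y$ contains $Q\setminus\Omega(0)$. Indeed, for $|x_2|<r$ and each
$\tau$, there is exactly one $\theta$ with $\im Y(\theta,\tau)=x_2$. As $\tau$
goes from $0$ to $T$, the corresponding point moves continuously from the front
of $\Gamma(0)$ to a distance at least $aT-C\delta$ to its right. By the
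intermediate value theorem it covers the required segment.

Define $S=\Upsilon\circ Y^{-1}$. By \eqref{CR}, the differential of $S$ is
multiplication by the complex number $q(0)/p(0)$. So $S$ is holomorphic in
$Q\setminus\overline{\Omega(0)}$. It is continuous up to the front arc of
$\Gamma(0)$, where $S=\bar z$. By \eqref{plemelj}, the function $S-E$ has the
same boundary values as $\vp_0$ on this arc. By Morera's theorem, $S-E$ is a
holomorphic continuation of $\vp_0$ to $Q$.

It remains to prove \eqref{L1}. Along a trajectory put $e=q/p-S_0'(y)$, which is
bounded by \eqref{pq}. From \eqref{yv} and \eqref{var},
$$
\dot e=a\big(W_2'+S_0''(y)\big)-(\dot y+a)S_0''(y)
-b\,(W_1^*)'\big(e+S_0'(y)\big)^2 .
$$
By \eqref{vel} and \eqref{traj}, this gives
$|\dot e|\le Cd(t)\big(k(\tau-t)+|e|\big)$. On the interface,
$|e(\tau)|\le Cd(\tau)$. Gronwall's inequality and \eqref{small} now yield
$$
|(S'-S_0')(Y(\theta,\tau))|=|e(0)|
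\le C\Big(d(\tau)+\int_0^\tau d(t)\,k(\tau-t)\,dt\Big).
$$
Integrate in $\theta$ and $\tau$. Since the Jacobian of $Y$ is bounded,
$$
\int_{Q\setminus\Omega(0)}|S'-S_0'|\,dA\le C\int_0^Td(t)\,dt .
$$
Outside the drop we have $\vp_0'=(S'-S_0')-(E'-S_0')$. Together with
\eqref{init}, this proves \eqref{L1} and Theorem \ref{thm:conv}. \qed

\begin{thebibliography}{99}

\bibitem{AN} T. Alazard and Q.-H. Nguyen. Endpoint Sobolev theory for the Muskat
equation. \emph{Comm. Math. Phys.} 397 (2023).

\bibitem{Caf} R. Caflisch. A simplified version of the abstract
Cauchy--Kowalewski theorem with weak singularities. \emph{Bull. Amer. Math.
Soc.} 23 (1990).

\bibitem{Cam} S. Cameron. Global well-posedness for the two-dimensional Muskat
problem with slope less than 1. \emph{Anal. PDE} 12 (2019).

\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo. Breakdown
of smoothness for the Muskat problem. \emph{Arch. Ration. Mech. Anal.} 208
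(2013).

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and
M. L\'opez-Fern\'andez. Rayleigh--Taylor breakdown for the Muskat problem with
applications to water waves. \emph{Ann. of Math.} 175 (2012).

\bibitem{CFM} A. Castro, D. Faraco and F. Mengual. Localized mixing zone for
Muskat bubbles and turned interfaces. \emph{Ann. PDE} 8 (2022).

\bibitem{CCGS} P. Constantin, D. C\'ordoba, F. Gancedo and R. M. Strain. On the
global existence for the Muskat problem. \emph{J. Eur. Math. Soc.} 15 (2013).
arXiv:1007.3744.

\bibitem{CG} D. C\'ordoba and F. Gancedo. Contour dynamics of incompressible 3-D
fluids in a porous medium with different densities. \emph{Comm. Math. Phys.} 273
(2007).

\bibitem{CL} D. C\'ordoba and O. Lazar. Global well-posedness for the 2D stable
Muskat problem in $H^{3/2}$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{Cr} D. Crowdy. Exact solutions to the unsteady two-phase Hele-Shaw
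problem. \emph{Quart. J. Mech. Appl. Math.} 59 (2006).

\bibitem{EMS} U. Ebert, B. Meulenbroek and L. Sch\"afer. Convective
stabilization of a Laplacian moving boundary problem with kinetic undercooling.
\emph{SIAM J. Appl. Math.} 68 (2007).

\bibitem{EE} V. Entov and P. Etingof. Bubble contraction in Hele-Shaw cells.
\emph{Quart. J. Mech. Appl. Math.} 44 (1991).

\bibitem{GGHPS} F. Gancedo, E. Garc\'ia-Ju\'arez, S. V. Haziot, N. Patel and
R. M. Strain. Nonlinear stability of 3D Muskat bubbles. arXiv:2609.30197.

\bibitem{GGPS1} F. Gancedo, E. Garc\'ia-Ju\'arez, N. Patel and R. M. Strain. On
the Muskat problem with viscosity jump: global in time results. \emph{Adv.
Math.} 345 (2019).

\bibitem{GGPS2} F. Gancedo, E. Garc\'ia-Ju\'arez, N. Patel and R. M. Strain.
Global regularity for gravity unstable Muskat bubbles. \emph{Mem. Amer. Math.
Soc.} 292 (2023).

\bibitem{GGPS3} F. Gancedo, E. Garc\'ia-Ju\'arez, N. Patel and R. M. Strain. On
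nonlinear stability of Muskat bubbles. \emph{J. Math. Pures Appl.} 194 (2025).

\bibitem{Ho} S. Howison. A note on the two-phase Hele-Shaw problem. \emph{J.
Fluid Mech.} 409 (2000).

\bibitem{KMV} A. H. Khalid, N. R. McDonald and J.-M. Vanden-Broeck. On the
motion of unsteady translating bubbles in an unbounded Hele-Shaw cell.
\emph{Phys. Fluids} 27 (2015).

\bibitem{LU} O. Ladyzhenskaya and N. Ural'tseva. \emph{Linear and Quasilinear
Elliptic Equations}. Academic Press, 1968.

\bibitem{Le} H. Lewy. Neuer Beweis des analytischen Charakters der L\"osungen
elliptischer Differentialgleichungen. \emph{Math. Ann.} 101 (1929).

\bibitem{Ri} S. Richardson. Hele Shaw flows with a free boundary produced by the
injection of fluid into a narrow channel. \emph{J. Fluid Mech.} 56 (1972).

\bibitem{SCH} M. Siegel, R. Caflisch and S. Howison. Global existence, singular
solutions, and ill-posedness for the Muskat problem. \emph{Comm. Pure Appl.
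Math.} 57 (2004).

\bibitem{Ta} S. Tanveer. Evolution of Hele-Shaw interface for small surface
tension. \emph{Philos. Trans. Roy. Soc. London A} 343 (1993).

\bibitem{TS} G. I. Taylor and P. G. Saffman. A note on the motion of bubbles in
a Hele-Shaw cell and porous medium. \emph{Quart. J. Mech. Appl. Math.} 12
(1959).

\bibitem{VM} G. L. Vasconcelos and M. Mineev-Weinstein. Selection of the
Taylor--Saffman bubble does not require surface tension. \emph{Phys. Rev. E} 89
(2014).

\bibitem{YT1} J. Ye and S. Tanveer. Global solutions for two-phase Hele-Shaw
bubble for a near-circular initial shape. arXiv:0810.2980.

\bibitem{YT2} J. Ye and S. Tanveer. Global existence for a translating
near-circular Hele-Shaw bubble with surface tension. arXiv:0907.2054.

\end{thebibliography}
\end{document}
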